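\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainlemma}[theorem]{Main Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\surf}{\mathfrak{S}}
\newcommand{\triang}{\mathfrak{T}}
\newcommand{\hexa}{\mathfrak{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Fun}{\C[\mathscr{R}_n(\surf)]}
\newcommand{\Cone}{\mathscr{C}^+_\lambda}

\title[Tropical coordinates for $\SL_n$-webs]{Tropical Fock--Goncharov coordinates for $\SL_n$-webs on surfaces: construction, and an obstruction to naturality}
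\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq 2$ and every ideally triangulated punctured surface, we construct a basis of embedded webs for the algebra of functions on the $\SL_n(\C)$-character variety. Weighted intersection numbers identify this basis with the cone defined by the Knutson--Tao rhombus inequalities and congruences modulo $n$. These numbers are also the exponents of the highest terms of the Fock--Goncharov trace polynomials. This extends a theorem of Douglas and Sun from $n=3$ to all ranks. For $n=3$ a single basis serves different triangulations. We prove that for $n\geq 5$ no basis of embedded webs has these properties for all triangulations, on every punctured surface with four possible exceptions.
\end{abstract}

\maketitle

\section{Introduction}

Let $\surf$ be a punctured surface, and let
\[
\mathscr{R}_n(\surf)=\mathrm{Hom}(\pi_1(\surf),\SL_n(\C))/\!\!/\,\SL_n(\C)
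\]
be its character variety. By work of Procesi and Sikora \cite{Sik}, the algebra $\Fun$ is spanned by the trace functions $\Tr_W$ of certain graphs $W$ in $\surf$, called webs. One would like to select a basis among these functions, and to list its elements by coordinates that can be read from the pictures.

For $n=2$ this is done by multi-curves and their intersection numbers with an ideal triangulation $\lambda$. For $n=3$, the non-elliptic webs form a basis \cite{Kup,SW}. Douglas and Sun \cite{DS1} gave them coordinates and showed that the values taken are cut out by rhombus inequalities and congruences modulo $3$; other coordinates were found by Frohman and Sikora \cite{FS}. Kim \cite{Kim} proved that the Douglas--Sun coordinates are the highest exponents of $\Tr_W$ in the Fock--Goncharov variables, and Shen, Sun and Weng \cite{SSW} expressed them as intersection numbers. The existence of a similar picture for $\SL_n$ is described as conjectural in \cite{DS1}.

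Our first result provides it. To each embedded $\SL_n$-web $W$ we assign a tuple $\Phi_\lambda(W)$ of weighted intersection numbers, such that $n\Phi_\lambda(W)$ consists of non-negative integers. We call $W$ \emph{$\lambda$-pointed} if the monomial $X^{\Phi_\lambda(W)}$ occurs in the trace polynomial of $W$. It is then automatically the highest term.

\begin{theorem}\label{thm:one}
Let $n\geq 2$, and let $\lambda$ be an ideal triangulation of a punctured surface $\surf$.
\begin{enumerate}
\item The values of $\Phi_\lambda$ on $\lambda$-pointed webs are exactly the points of the Knutson--Tao cone $\Cone$. Equivalently, the integer coordinates $n\Phi_\lambda$ are characterized by finitely many rhombus inequalities and congruences modulo $n$.
\item If one $\lambda$-pointed web is chosen for each point of $\Cone$, the trace functions of the chosen webs form a basis of $\Fun$.
\item There is an explicit choice $h\mapsto W_h$ for which the highest term of $\Tr_{W_h}$ is $\pm X^h$. These functions form a $\Z$-basis of the ring of invariants that are integer polynomials in the matrix entries.
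\end{enumerate}
\end{theorem}

Call a set of embedded webs a \emph{$\lambda$-adapted basis} if its members are $\lambda$-pointed, $\Phi_\lambda$ is injective on it, and its trace functions form a basis. The webs $W_h$ form such a basis, but they depend on $\lambda$. For $n=3$ more is true: the non-elliptic basis is adapted to every triangulation without self-folded triangles, and its coordinates change by tropical cluster transformations \cite{DS2,Kim,SSW}. The strongest form of Theorem~\ref{thm:one} would assert the same for all $n$. Our second result disproves this.

\begin{theorem}\label{thm:two}
Let $n\geq 5$, and let $\surf$ have genus $g$ and $p\geq 1$ punctures, with $g+p\geq 4$. There are three ideal triangulations of $\surf$ such that no basis of embedded webs is adapted to all three.
\end{theorem}

Thus the dependence on $\lambda$ in Theorem~\ref{thm:one} is forced. We do not decide whether a triangulation-independent basis exists when $n=4$, or when $(g,p)$ is one of $(0,3)$, $(1,1)$, $(1,2)$, $(2,1)$.

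Web bases in the disk were constructed for all $n$ by Westbury \cite{Wes} and Fontaine \cite{Fon}. For $n=4$ there is a rotation-invariant basis in the disk \cite{GPPSS}, with a clasped version \cite{EG}. Cremaschi and Douglas \cite{CD} treated the annulus for all $n$. Coordinates have also been found for $\mathfrak{sp}_4$-webs \cite{ISY} and for $\SL_3$-webs on closed surfaces \cite{SunW}. To our knowledge, Theorem~\ref{thm:one} is new for every $n\geq 4$. The cone $\Cone$ is the set of positive tropical points of Goncharov and Shen \cite{GS1}. Theta functions give canonical bases indexed by tropical points for closely related moduli spaces \cite{GHKK,GS2}, but they are not constructed as webs.

Several ingredients come from earlier work. The use of tripods follows \cite{SSW} for $n=3$, and Le's networks in affine buildings \cite{Le}. Our local webs are grids in the spirit of the growth diagrams of \cite{Wes,Fon}, and we join them by ladders as in \cite{Kup,DS1}. The function behind Theorem~\ref{thm:two} is a variant, with two legs of label $2$, of the $6$-valent vertex of Grlj, Khovanov, Wu and Zhang \cite{GKWZ}.

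\section{Global webs}

\subsection{Topological setting}
The surface $\surf$ is obtained from a closed connected oriented surface by removing a non-empty finite set, and $\chi(\surf)<0$. Ideal triangulations may have self-folded triangles.

Put $V=\C^n$ and $[k]=\{1,\dots,k\}$. For $I\subseteq[n]$, let $e_I\in\Z^n$ be its indicator vector. For $y\in\Z^n$ put
\[
|y|=y_1+\dots+y_n,\qquad y[k]=y_1+\dots+y_k-k|y|/n.
\]

\subsection{Webs}
\begin{definition}
A \emph{web} is a finite trivalent graph embedded in $\surf$, possibly with circle components, whose oriented edges carry labels in $\{1,\dots,n-1\}$. Reversing an edge replaces its label $j$ by $n-j$. At each vertex the three inward labels sum to $0$ modulo $n$. A \emph{diagram} is defined in the same way, except that edges may cross.
\end{definition}

This is the convention of \cite{Fon}. Edges labeled $0$ or $n$ are erased whenever a construction produces them. After reversing edges, each vertex merges $j$ and $j'$ into $j+j'$, or splits $j+j'$ into $j$ and $j'$.

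Given an $\SL_n(\C)$-local system, place $\Lambda^jV$ on each edge with label $j$, and place the wedge product or its transpose at each vertex. Contracting these tensors by parallel transport gives $\Tr_W\in\Fun$. This function is unchanged by homotopies of the diagram. It is defined up to a sign, which will not matter.

In bases, $\Tr_W$ is a signed sum over \emph{states}. A piece of an edge with label $j$ carries a $j$-element subset of $[n]$, and reversal takes complements. At a vertex, the large subset is the disjoint union of the two small ones. Transport by a matrix contributes one of its $j\times j$ minors. We call $[j]$ the \emph{top state}.

\subsection{Lengths of paths}
For $0\leq j,k\leq n$ put
\[
w_k(j)=\min(j,k)-jk/n.
\]
We regard $w_k$ as a function on $\Z/n$. It is concave on $[0,n]$ and vanishes at both ends, so it is subadditive on $\Z/n$. Also $w_k(n-j)=w_{n-k}(j)$ and $w_2\leq 2w_1$.

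Let $\gamma$ be an oriented path transverse to a diagram. At each crossing, orient the edge so that it passes from the right of $\gamma$ to the left, and read its label $j$. The \emph{$k$-length} $\ell_k(\gamma)$ is the sum of the resulting numbers $w_k(j)$. Note that $\ell_k(\gamma^{-1})=\ell_{n-k}(\gamma)$.

\section{Global coordinates for webs}

\subsection{Dotted ideal triangulations}
Name the corners of each triangle $\triang$ of $\lambda$ by $p,q,r$, counterclockwise. The \emph{dots} of $\triang$ are the points with barycentric coordinates $(a,b,c)/n$, for non-negative integers $a+b+c=n$, other than the corners. Dots on glued sides are identified. We write $(E,k)$ for the $k$-th dot along an oriented edge $E$, so that $(E,k)=(E^{-1},n-k)$.

The \emph{tripod} of $\triang$ consists of an interior point $z$ and three disjoint legs running from $z$ to $p,q,r$.

\begin{definition}
The \emph{length} of a diagram at an edge dot $(E,k)$ is $\ell_k(E)$. Its length at an interior dot $(a,b,c)$ is
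\[
\ell_a(zp)+\ell_b(zq)+\ell_c(zr).
\]
For a web $W$ and a dot $v$, let $\Phi_v(W)$ be the least length at $v$ of a web isotopic to $W$. Put $\Phi_\lambda(W)=(\Phi_v(W))_v$.
\end{definition}

Equivalently, one may fix $W$ and isotope the edge or the tripod.

\subsection{Trace polynomials}\label{ss:FG}
Attach a variable $X_v$ to every dot. We recall the Fock--Goncharov local system \cite[\S9]{FG} in its planar network form; compare \cite{CS}. Only the formulas below are used.

Fix a triangle. A \emph{node} is a pair $(y,x)$ of non-negative integers with $x+y\leq n-1$. We call $y$ its row and $x$ its position. A \emph{lattice path} descends to row $0$ by steps $(y,x)\to(y-1,x)$ or $(y,x)\to(y-1,x+1)$. It \emph{passes} the interior dot $(a,b,c)$ if it contains a node in row $b$ at a position less than $c$. Its weight is the product of the variables of the dots it passes. Define $n\times n$ matrices by
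\begin{align*}
N_{ij}&=\sum\text{ weights of lattice paths from }(n-j,j-1)\text{ to }(0,i-1),\\
M_{ij}&=\Big(\prod_{b\geq j}X_{abc}\Big)\sum\text{ weights of lattice paths from }(j-1,0)\text{ to }(0,i-1),
\end{align*}
where the product is over interior dots. The matrix $M$ is upper triangular and $N$ is lower triangular, with
\begin{equation}\label{eq:diag}
M_{jj}=\prod_{b+c\geq j}X_{abc},\qquad N_{jj}=\prod_{c\geq j}X_{abc}.
\end{equation}
Let $\widehat M,\widehat N$ be these matrices divided by the $n$-th roots of their determinants.

The tripod cuts $\triang$ into three sectors, one for each of the oriented sides $pq$, $qr$, $pr$. Each sector carries a copy of $V$. Transport from the sector $pq$ to the sector $pr$ is $\widehat M$, from $qr$ to $pr$ is $\widehat N$, and from $pq$ to $qr$ is $\widehat N^{-1}\widehat M$.

Orient each edge $E$ like one of the two sides glued along it. If the other side has the opposite orientation, change its basis by the antidiagonal matrix with alternating entries $1,-1,\dots$. This change matches the top states of the two sides. Transport across $E$ from right to left is the diagonal matrix
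\begin{equation}\label{eq:edge}
\prod_{k=1}^{n-1}X_{(E,k)}^{-k/n}\,\mathrm{diag}(\underbrace{X_{(E,k)},\dots,X_{(E,k)}}_{k},1,\dots,1).
\end{equation}

Evaluating a function in $\Fun$ on this local system gives a Laurent polynomial in the $X_v^{1/n}$, its \emph{trace polynomial}. Let $\deg_v$ denote the largest exponent of $X_v$. A term is the \emph{highest term} if it has the largest exponent in every variable at once.

\subsection{Degree bounds}
\begin{lemma}\label{lem:minors}
Let $v=(a,b,c)$ be an interior dot.
\begin{enumerate}
\item The $j\times j$ minors of $\widehat M$, $\widehat N^{-1}\widehat M$ and $\widehat N$ have $\deg_v$ at most $w_{n-a}(j)$, $w_b(j)$ and $w_c(j)$, respectively.
\item Let $|I|=j$. The minor $\Delta_I(N)$ with rows $I$ and columns $[j]$ has a highest term with coefficient $1$. The exponent of $X_v$ in this term is $\min(c,|I\cap[n-a]|)$.
\end{enumerate}
\end{lemma}

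\begin{proof}
By the Lindstr\"om--Gessel--Viennot lemma, each minor of the matrix $(N\,|\,M)$ is a signed sum over families of node-disjoint lattice paths.

(1) At most $c$ paths of such a family pass $v$. The prefactor in $M$ contains $X_v$ only in the first $b$ columns. Hence a minor using $j$ columns of $M$, and any number of columns of $N$, has degree at most $c+\min(j,b)$. Every entry of $M$ and $N$ has degree at most $1$. So the $j\times j$ minors of $M$ and $N$ have degrees at most $\min(j,b+c)$ and $\min(j,c)$.

By \eqref{eq:diag}, the exponent of $X_v$ is $b+c$ in $\det M$ and $c$ in $\det N$. Cramer's rule now bounds the degree of a $j\times j$ minor of $N^{-1}M$ by $\min(j,b)$. Normalizing the determinants gives the claim.

(2) Write $I=\{i_1<\dots<i_j\}$. By planarity, a disjoint family joins $(n-s,s-1)$ to $(0,i_s-1)$ for each $s$. Consider the path with these endpoints whose position in row $y$ is $\max(s-1,\,i_s-1-y)$. These $j$ paths are disjoint. The $s$-th one passes $v$ exactly when $s\leq c$ and $i_s\leq b+c$.

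Any other path with the same endpoints has position at least as large in every row, and larger in some row. Its weight is therefore a proper divisor of the weight of this path.
\end{proof}

\begin{lemma}\label{lem:degree}
For every diagram $W$ and dot $v$, the degree $\deg_v\Tr_W$ is at most the length of $W$ at $v$. In particular, $\deg_v\Tr_W\leq\Phi_v(W)$ for every web.
\end{lemma}

\begin{proof}
An edge variable enters the state sum only where $W$ crosses its edge. By \eqref{eq:edge}, a state $I$ with $|I|=j$ contributes the exponent $e_I[k]\leq w_k(j)$.

An interior variable enters only where $W$ crosses the tripod of its triangle. The matrices $\widehat M$, $\widehat N^{-1}\widehat M$, $\widehat N$ are the transports from right to left across $pz$, $zq$, $zr$. Apply Lemma~\ref{lem:minors}(1), using $\ell_{n-a}(pz)=\ell_a(zp)$.
\end{proof}

\begin{lemma}\label{lem:cancel}
Suppose that finitely many Laurent polynomials have highest terms with distinct exponents, and let $F$ be a linear combination of them with non-zero coefficients. Then $F\neq0$, and $\deg_vF$ is the largest of their degrees in $X_v$. If $F$ has a highest term, its exponent is that of one of the summands.
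\end{lemma}

\begin{proof}
Order exponents lexicographically, starting with the variable $X_v$. The largest of the highest terms occurs in only one summand, so it does not cancel.
\end{proof}

\section{Knutson--Tao cone}

\subsection{Rhombus numbers}
Let $h$ be a real function on the dots, extended by $0$ to the corners of the triangles. The dots divide each triangle into $n^2$ small triangles, and two adjacent small triangles form a rhombus. Its \emph{rhombus number} is the sum of $h$ over the two obtuse vertices minus the sum over the two acute vertices.

\begin{definition}
The \emph{Knutson--Tao cone} $\Cone$ consists of the functions $h$ all of whose rhombus numbers lie in $\Z_{\geq0}$.
\end{definition}

For $n=3$, multiplication by $3$ identifies $\Cone$ with the cone of \cite{DS1}. We use the following form of the Littlewood--Richardson rule. Here $V_\alpha$ is the irreducible representation of $\SL_n(\C)$ with highest weight $\alpha$.

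\begin{fact}[\cite{KT}]\label{fact:KT}
The dimension of $\mathrm{Hom}_{\SL_n}(V_\alpha\otimes V_\beta,V_\mu)$ is the number of functions on one dotted triangle that have rhombus numbers in $\Z_{\geq0}$ and take the values $\alpha[k]$, $\beta[k]$, $\mu[k]$ at the $k$-th dots of $pq$, $qr$, $pr$.
\end{fact}

\subsection{From cone points to tableaux}
We need the classical passage from hives to tableaux in the following form.

\begin{lemma}\label{lem:tableau}
Let $h\in\Cone$ and fix a triangle. There are a partition $\alpha\in\Z^n$ and subsets $I_1,\dots,I_m$ of $[n]$, with $m\geq1$, having the following properties. Put $t_i(k)=|I_i\cap[k]|$.
\begin{enumerate}
\item For each $k$, the sequence $t_1(k),\dots,t_m(k)$ is weakly increasing.
\item For $0\leq i\leq m$, the vector $\mu^i=\alpha+e_{I_1}+\dots+e_{I_i}$ is a partition.
\item At every dot of the triangle,
\[
h(a,b,c)=\alpha[n-a]+\sum_{i=1}^m\Big(\min\big(c,t_i(n-a)\big)-c|I_i|/n\Big).
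\]
\end{enumerate}
\end{lemma}

\begin{proof}
Each quantity $2h(E,k)-h(E,k-1)-h(E,k+1)$ is a sum of two rhombus numbers. So there are partitions $\alpha,\beta$, with last part $0$, such that $h$ takes the values $\alpha[k]$ along $pq$ and $\beta[k]$ along $qr$. For $0\leq c\leq k\leq n$ put
\[
H(k,c)=h(n-k,k-c,c)+k|\alpha|/n+c|\beta|/n.
\]
This function has the same rhombus numbers as $h$. It is integral on two sides of the triangle, hence everywhere.

Two of the three families of rhombus inequalities say that the numbers $H(k,c)-H(k,c-1)$ form a Gelfand--Tsetlin pattern with top row $\beta$. Thus there is a semistandard tableau of shape $\beta$ such that
\[
H(k,c)=\alpha_1+\dots+\alpha_k+\#\{\text{entries}\leq k\text{ in the first }c\text{ rows}\}.
\]
Let $I_1,\dots,I_m$ be its columns from right to left; for the empty tableau take one empty column. Properties (1) and (3) follow.

The third family of inequalities says that
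\begin{equation}\label{eq:LR}
\alpha_k+\#\{k\text{'s in the first }c\text{ rows}\}\geq\alpha_{k+1}+\#\{(k+1)\text{'s in the first }c+1\text{ rows}\}
\end{equation}
for $c<k$. By column strictness it then holds for all $c$.

To prove (2), fix $i$ and $k$. If none of $I_1,\dots,I_i$ contains $k+1$, then $\mu^i_k\geq\mu^i_{k+1}$ is clear. Otherwise let $c+1$ be the lowest row in which these columns contain $k+1$. In each remaining column, a $k$ in the first $c$ rows has a $k+1$ directly below it. Removing the remaining columns from both sides of \eqref{eq:LR} therefore gives $\mu_k^i\geq\mu^i_{k+1}$.
\end{proof}

\section{Main result: global coordinates}

\subsection{Honeycomb-webs in ideal triangles}\label{ss:honey}
Fix $h\in\Cone$ and a triangle $\triang$, with the notation of Lemma~\ref{lem:tableau}. Let $u=\max(1,\mu_1^m)$. On the grid $0\leq i\leq m$, $0\leq s\leq u$, define
\[
f(i,s)=\big(\min(\mu_1^i,s),\dots,\min(\mu_n^i,s)\big)\in\Z^n.
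\]
Triangulate the grid by the directed edges from $(i,s)$ to $(i+1,s)$, to $(i,s+1)$ and to $(i+1,s+1)$. Along each of them, $f$ increases by a vector of zeros and ones. Label the edge by the number of ones. In each small triangle, the label of the diagonal is the sum of the other two labels.

Place the grid in $\triang$ with the line $s=0$ near $p$, the point $(0,u)$ near $q$, and $(m,u)$ near $r$. The \emph{honeycomb-web} of $h$ in $\triang$ is the dual trivalent graph. Each dual edge crosses its grid edge from right to left and inherits its label.

The labels on the line $s=0$ vanish. Along the line with first coordinate $i$, the labels are the column lengths of $\mu^i$, so this line has $k$-length $\mu^i[k]$. Along the line $s=u$ the labels are $|I_1|,\dots,|I_m|$. By Lemma~\ref{lem:tableau}(3), it follows that
\begin{equation}\label{eq:sides}
\ell_k(E)=h(E,k)\qquad\text{for each side }E\text{ of }\triang.
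\end{equation}

\subsection{Ladder gluing construction}
By \eqref{eq:sides}, the number of strands with label $j$ that cross $E$ is $2h(E,j)-h(E,j-1)-h(E,j+1)$. So the two honeycombs adjacent to $E$ present the same labels, possibly in different orders.

Two neighboring parallel strands with labels $j>j'$ can exchange labels by a \emph{rung}: split $j-j'$ off the first and merge it into the second. In a thin biangle beside each edge, use such rungs to pass from one order to the other. Call the resulting embedded web $W_h$.

\begin{mainlemma}\label{lem:main}
For every $h\in\Cone$ we have $\Phi_\lambda(W_h)=h$, and $\Tr_{W_h}$ has highest term $\pm X^h$.
\end{mainlemma}

We prove this in \S\ref{sec:mainlemma}.

\subsection{Proof of Theorem \ref{thm:one}}
By the main lemma and Lemma~\ref{lem:cancel}, the functions $\Tr_{W_h}$ are linearly independent.

To see that they span, retract $\surf$ to the dual graph of $\lambda$. Then $\Fun$ is the ring of functions on $\SL_n^{\text{edges}}$ invariant under $\SL_n^{\text{triangles}}$. The Peter--Weyl theorem decomposes it as a direct sum indexed by a dominant weight $\nu_E$ for each edge. Each summand is a tensor product, over the triangles, of the spaces in Fact~\ref{fact:KT}. Its dimension is therefore the number of $h\in\Cone$ with $h(E,k)=\nu_E[k]$ for all $E$ and $k$.

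For $L>0$, let $\mathscr F_L$ be the sum of the finitely many summands with all $\nu_E[k]\leq L$. Every constituent $V_\nu$ of $\bigotimes_i\Lambda^{j_i}V$ satisfies $\nu[k]\leq\sum_iw_k(j_i)$. So \eqref{eq:sides} shows that $\Tr_{W_h}\in\mathscr F_L$ whenever all edge coordinates of $h$ are at most $L$. The number of such $h$ is $\dim\mathscr F_L$. Hence these functions span $\mathscr F_L$, and the $\Tr_{W_h}$ form a basis of $\Fun$.

An integer polynomial in the matrix entries has a trace polynomial with integer coefficients. Expand such an invariant in our basis and choose a maximal $h$ that occurs. The coefficient of $\Tr_{W_h}$ is, up to sign, the coefficient of $X^h$, so it is an integer. Subtracting and repeating proves (3).

Finally, let $W$ be $\lambda$-pointed. By Lemma~\ref{lem:degree}, $\Tr_W$ has a highest term with exponent $h=\Phi_\lambda(W)$. By Lemma~\ref{lem:cancel}, $h\in\Cone$, and $\Tr_W$ is a non-zero multiple of $\Tr_{W_h}$ plus a combination of the $\Tr_{W_{h'}}$ with $h'<h$ coordinatewise. There are finitely many such $h'$. Together with the main lemma, this proves (1) and (2). \qed

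\section{Proof of the main lemma}\label{sec:mainlemma}

By Lemma~\ref{lem:degree}, it suffices to show that $\Phi_\lambda(W_h)\leq h$ and that $X^h$ has coefficient $\pm1$.

\subsection{Short tripods}
At edge dots the inequality follows from \eqref{eq:sides}. Let $(a,b,c)$ be an interior dot. Abbreviate $t_i=t_i(n-a)$ and $j_i=|I_i|$. By Lemma~\ref{lem:tableau}(1), there is an index $i_0$ such that $t_i\leq c$ for $i\leq i_0$ and $t_i\geq c$ for $i>i_0$.

Put the center of the tripod at $(i_0,u)$. Run the leg to $p$ along the line $i=i_0$, and the other two legs along the line $s=u$. The length of this tripod is
\[
\mu^{i_0}[n-a]+\sum_{i\leq i_0}w_{n-b}(j_i)+\sum_{i>i_0}w_c(j_i).
\]
We have $\mu^{i_0}[n-a]=\alpha[n-a]+\sum_{i\leq i_0}(t_i-(n-a)j_i/n)$. Also $w_{n-b}(j)\leq bj/n$ and $w_c(j)\leq c-cj/n$. Thus the length is at most
\[
\alpha[n-a]+\sum_{i\leq i_0}(t_i-cj_i/n)+\sum_{i>i_0}(c-cj_i/n)=h(a,b,c).
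\]

\subsection{Reduction to one triangle}
We now extract the coefficient of $X^h$ from the state sum. For $|I|=j$, equality $e_I[k]=w_k(j)$ holds for all $k$ only when $I=[j]$. By \eqref{eq:edge} and \eqref{eq:sides}, every strand crossing an edge of $\lambda$ must therefore be in its top state.

A rung sends the top states $[j],[j']$ to $[j'],[j]$ with coefficient $\pm1$, the rung carrying $[j]\setminus[j']$. Since the highest weight space is one-dimensional, each ladder contributes $\pm1$ and has top states on both sides.

Different triangles have different interior variables. It remains to consider one honeycomb with top states on all three sides, and to show that its monomial with the exponents $h(a,b,c)$ has coefficient $\pm1$.

\subsection{The highest term of a honeycomb}
Push the honeycomb into the sector $pr$. Its strands from $pq$ are then transported by $\widehat M$, and its strands from $qr$ by $\widehat N$.

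Since $\widehat M$ is upper triangular, the strands from $pq$ remain in their top states. By \eqref{eq:diag} they contribute the monomial with exponents $\alpha[n-a]$. The strands from $qr$ pass to states $J_1,\dots,J_m$, with $|J_i|=|I_i|$, and contribute $\prod_i\Delta_{J_i}(\widehat N)$.

A state of the honeycomb itself is a function $g$ from the grid to $\Z^n$ with $g(i,0)=0$, whose increments are vectors of zeros and ones with the prescribed numbers of ones. Each such state has coefficient $\pm1$. The boundary conditions say that $g=f$ on the lines $i=0$ and $i=m$, and that
\[
g(i,u)=\alpha+e_{J_1}+\dots+e_{J_i}.
\]
Put $t'_i(k)=|J_i\cap[k]|$. The vector $g(i,u)$ is a sum of indicator vectors whose sizes are the column lengths of $\mu^i$. Hence $g(i,u)[k]\leq\mu^i[k]$, that is,
\begin{equation}\label{eq:dom}
t'_1(k)+\dots+t'_i(k)\leq t_1(k)+\dots+t_i(k),
\end{equation}
with equality for $i=m$. Moreover, if equality holds for a given $i$ and all $k$, then all those indicator vectors are top states, so $g=f$ on that line.

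Fix $k$ and $c$, and choose $i_0$ as before for the sequence $t_i(k)$. By \eqref{eq:dom},
\begin{equation}\label{eq:min}
\sum_i\min(c,t'_i(k))\leq\sum_{i\leq i_0}t'_i(k)+c(m-i_0)\leq\sum_i\min(c,t_i(k)).
\end{equation}
Suppose that $g$ contributes to the desired monomial. By Lemmas~\ref{lem:minors}(2) and \ref{lem:tableau}(3), the two ends of \eqref{eq:min} agree whenever $1\leq c<k<n$. They also agree for $c\geq k$, because the two sequences have the same sum.

It follows that $(t'_i(k))_i$ is a rearrangement of the increasing sequence $(t_i(k))_i$. Then \eqref{eq:dom} forces the two sequences to be equal. Since this holds for every $k<n$, we get $J_i=I_i$ for all $i$, and hence $g=f$. By Lemma~\ref{lem:minors}(2), this single state contributes the desired monomial with coefficient $\pm1$. \qed

\section{Changing the triangulation}

In this section $n\geq5$, and $\surf$ has genus $g$ and $p$ punctures, with $g+p\geq4$. We construct a function whose degrees at three dots are small, and show that webs which are equally small at those dots cannot span it.

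\subsection{An ideal hexagon}\label{ss:hex}
Mark six points $A,P,B,Q,C,R$ counterclockwise on the boundary of a disk. Attach three bands, going around $P$, $Q$ and $R$, so that one band foot lies between any two consecutive marked points. The result $\Sigma$ is a four-holed sphere. List its boundary circles as $\partial_R,\partial_P,\partial_Q,\partial_O$, where the last contains $A,B,C$.

Put $b=\max(1,5-p)$. Along the first $b$ circles attach one connected surface of genus $g-b+1$ with $p+b-4$ punctures. Cap the other circles with once-punctured disks. This produces $\surf$, and every component of $\surf\setminus\Sigma$ contains a puncture.

Join the six marked points to punctures by disjoint paths outside $\Sigma$. The disk then extends to an ideal hexagon $\hexa$, whose corners we again call $A,P,B,Q,C,R$. Each band core closes up through the disk to a loop, and each side of $\hexa$ meets one of these loops once. So the sides are essential arcs, and hence so are the diagonals. Choose ideal triangulations
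\[
\lambda_1\text{ containing }AC,\qquad\lambda_2\text{ containing }BR,\qquad\lambda_3\text{ containing the triangle }PQR.
\]
Let $v_1=(AC,2)$ and $v_2=(BR,1)$. Let $v_3$ be the dot of $PQR$ with weights $(1,1,n-2)$. We will be concerned with the three bounds
\begin{equation}\label{eq:bounds}
\kappa_1=1,\qquad\kappa_2=1-2/n,\qquad\kappa_3=1+2/n.
\end{equation}

Fix a lift of $\hexa$ to the universal cover. For a web $W$, a \emph{face} is a component of the complement of its preimage. Each corner of $\hexa$ determines a face, denoted by the same letter. Let $d_k(y,y')$ be the least $k$-length of a path from the face $y$ to the face $y'$.

Faces have a \emph{rank} in $\Z/n$, which increases by $j$ when a path crosses an edge with label $j$. We normalize it so that $A$ has rank $1$. Subadditivity of $w_k$ gives
\begin{equation}\label{eq:rank}
d_k(y,y')\geq w_k(\operatorname{rank}y'-\operatorname{rank}y).
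\end{equation}

\subsection{A planar obstruction}
\begin{lemma}\label{lem:planar}
Let $W$ be a web for which $A,P,B,Q,C,R$ have ranks $1,2,1,2,1,3$, and for which $d_2(R,P)$ and $d_2(R,Q)$ are at least $1+2/n$. Then $\Phi_{v_i}(W)>\kappa_i$ for some $i\in\{1,2,3\}$.
\end{lemma}

\begin{proof}
Assume that $\Phi_{v_1}(W)\leq\kappa_1$ and $\Phi_{v_2}(W)\leq\kappa_2$. Then there are paths $\gamma_1$ from $A$ to $C$ and $\gamma_2$ from $B$ to $R$ in the universal cover, with $\ell_2(\gamma_1)\leq1$ and $\ell_1(\gamma_2)\leq1-2/n$.

\emph{Step 1. The ranks along the two paths.} Write each label on $\gamma_1$ either as $1$, of $2$-length $1-2/n$, or as $-i$ with $1\leq i\leq n-2$, of $2$-length $2i/n$. Suppose that there are $s$ labels of the first kind, and let $t$ be the sum of the numbers $i$. As $A$ and $C$ have the same rank, $t-s=en$ for an integer $e$, and $\ell_2(\gamma_1)=s+2e$. If $e>0$ this is at least $2$. If $e<0$ it is at least $n-2$. So $e=0$ and $s=t\leq1$. Thus $\gamma_1$ visits only $A$, $C$, and at most one further face, of rank $0$ or $2$.

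Write each label on $\gamma_2$ as $-i$ with $1\leq i\leq n-1$, of $1$-length $i/n$. The numbers $i$ have sum at most $n-2$. So the ranks along $\gamma_2$ are represented by integers decreasing strictly from $1$ to $3-n$. In particular, rank $2$ never occurs, rank $1$ occurs only at the start, and rank $0$ can occur only after the first crossing.

\emph{Step 2. A separating path.} The endpoints of $\gamma_1$ and $\gamma_2$ interlace on the circle at infinity, so the paths visit a common face. By Step 1, either $B$ is the same face as $A$ or $C$, or a face of rank $0$ is adjacent to all of $A,B,C$. In each case there is a path from $B$ to $A$ or to $C$ that visits only faces of rank $0$ or $1$.

The remaining argument is symmetric in $P$ and $Q$, so assume that this path ends at $A$. It separates $P$ from both $Q$ and $R$. Consequently, in any tripod with ends $P,Q,R$, either the leg to $P$ visits a face of rank $0$ or $1$, or each of the other two legs does.

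\emph{Step 3. The length of a tripod.} Let $z$ be the center, and let $\tau$ be the length at $v_3$. It is the sum of the $2$-length of the leg from $R$ to $z$ and the $1$-lengths of the legs from $z$ to $P$ and $Q$. Since $d_2\leq2d_1$, any faces $x,x',y$ satisfy
\begin{equation}\label{eq:avg}
d_2(y,z)+d_1(z,x)+d_1(z,x')\geq\tfrac12\big(d_2(y,x)+d_2(y,x')\big).
\end{equation}
Let $x,y$ have ranks $\rho,\rho'\in\{0,1\}$. Then \eqref{eq:rank} gives
\begin{gather*}
d_2(R,x)\geq\frac{2(3-\rho)}n,\qquad d_1(x,P),\ d_1(x,Q)\geq1-\frac{2-\rho}n,\\
d_2(y,x)\geq\frac{2(\rho'-\rho)}n,\qquad d_2(y,P)\geq1-\frac{2(2-\rho')}n.
\end{gather*}
The first of these uses $w_2(n-3)=6/n$, which is where $n\geq5$ is needed.

If the leg to $P$ visits such a face $x$, then \eqref{eq:avg} yields
\[
\tau\geq\tfrac12\big(d_2(R,x)+d_2(R,Q)\big)+d_1(x,P)\geq\tfrac32+\tfrac2n.
\]
Otherwise the leg to $Q$ visits such a face $x$, and the leg to $R$ visits such a face $y$. Then
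\[
\tau\geq d_2(R,y)+\tfrac12\big(d_2(y,x)+d_2(y,P)\big)+d_1(x,Q)\geq\tfrac32+\tfrac2n.
\]
In both cases $\tau>\kappa_3$.
\end{proof}

\subsection{A function with small degrees}
Consider diagrams in $\hexa$ with one leg on each side. The legs on $AP$, $BQ$, $CR$ point inward and the legs on $PB$, $QC$, $RA$ point outward, with labels $1,1,2$ in both cases. Such a diagram defines a multilinear function of
\[
x_1\in V,\quad\xi_1\in V^*,\quad x_2\in V,\quad\xi_2\in V^*,\quad\omega\in\Lambda^2V,\quad\eta\in\Lambda^2V^*,
\]
attached in this order to $AP,PB,BQ,QC,CR,RA$. Joining the legs through the three bands gives a diagram on $\surf$. Its trace function is the contraction of the multilinear function with the holonomies along the bands.

Put $s_i=\xi_i(x_i)$ for $i=1,2$, and $s_3=\eta(\omega)$. Define operators $K_1,K_2,K_3$ on $V$ by
\[
\iota_{\xi_i}(x_i\wedge x)=s_ix-K_ix\quad(i=1,2),\qquad\iota_\eta(\omega\wedge x)=s_3x-K_3x.
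\]
Thus $K_ix=\xi_i(x)x_i$ for $i=1,2$, while $K_3$ is the contraction of one index of $\omega$ with one index of $\eta$. Their traces are $s_1,s_2,2s_3$. Expanding the product gives
\begin{align}
\theta&:=\tr\big[(s_3-K_3)(s_2-K_2)(s_1-K_1)\big]-(n-4)s_1s_2s_3\label{eq:theta1}\\
&\phantom{:}=s_3\tr(K_2K_1)+s_2\tr(K_3K_1)+s_1\tr(K_3K_2)-\tr(K_3K_2K_1).\label{eq:theta2}
\end{align}
Let $\Theta\in\Fun$ be the contraction of $\theta$ along the bands.

\begin{lemma}\label{lem:theta}
In the variables of $\lambda_i$ we have $\deg_{v_i}\Theta\leq\kappa_i$, for $i=1,2,3$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:degree} to each term of \eqref{eq:theta1} for $i=1,2$, and to each term of \eqref{eq:theta2} for $i=3$.

The first term of \eqref{eq:theta1} is the web formed by a counterclockwise circle with the six legs attached. Its arcs facing $A,P,B,Q,C,R$ have labels $1,2,1,2,1,3$. Passing through the central face gives
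\[
\ell_2(AC)=w_2(n-1)+w_2(1)=1,\qquad\ell_1(BR)=w_1(n-1)+w_1(3)=1-2/n.
\]
The second term consists of three arcs cutting off $P,Q,R$. For it, $\ell_2(AC)=0$ and $\ell_1(BR)=w_1(2)=1-2/n$.

The tripod of $PQR$ cuts $\hexa$ into three sectors. The sector of $A$ contains $\eta$ and $x_1$, that of $B$ contains $\xi_1$ and $x_2$, and that of $C$ contains $\xi_2$ and $\omega$. A strand with label $1$ going directly from one sector to another contributes the following length at $v_3$:
\[
A\to B,\ B\to C:\ 1-\tfrac1n;\qquad B\to A,\ C\to B:\ \tfrac1n;\qquad A\to C:\ 1-\tfrac2n;\qquad C\to A:\ \tfrac2n.
\]
Split the legs $\omega$ and $\eta$ into two strands each, close to the boundary. Up to non-zero scalars, the terms of \eqref{eq:theta2} are the following diagrams, in which crossings are allowed.
\[
\begin{array}{c|c|c}
\text{term}&\text{strands}&\text{length at }v_3\\ \hline
s_3\tr(K_2K_1)&x_1\to\xi_2,\ x_2\to\xi_1,\ \omega\to\eta,\ \omega\to\eta&(1-\frac2n)+0+\frac2n+\frac2n\\[2pt]
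s_2\tr(K_3K_1)&x_1\to\eta,\ x_2\to\xi_2,\ \omega\to\xi_1,\ \omega\to\eta&0+(1-\frac1n)+\frac1n+\frac2n\\[2pt]
s_1\tr(K_3K_2)&x_1\to\xi_1,\ x_2\to\eta,\ \omega\to\xi_2,\ \omega\to\eta&(1-\frac1n)+\frac1n+0+\frac2n\\[2pt]
\tr(K_3K_2K_1)&x_1\to\xi_2,\ x_2\to\eta,\ \omega\to\xi_1,\ \omega\to\eta&(1-\frac2n)+\frac1n+\frac1n+\frac2n
\end{array}
\]
Each length equals $1+2/n$.
\end{proof}

\subsection{A linear functional}
\begin{lemma}\label{lem:eps}
There is a linear functional $\varepsilon$ on $\Fun$ such that $\varepsilon(\Theta)\neq0$, and such that every web with $\varepsilon(\Tr_W)\neq0$ satisfies the hypotheses of Lemma~\ref{lem:planar}.
\end{lemma}

\begin{proof}
Consider the local system that is trivial away from the six sides of $\hexa$, and whose transport into $\hexa$ across a side $E$ is $\delta_E\sigma_E$. Here $\delta_E$ is a variable diagonal matrix of determinant $1$. The matrix $\sigma_E$ is a signed permutation matrix of determinant $1$. It induces the transpositions $(12)$, $(23)$, $(13)$ on the sides $AP$, $BQ$, $CR$, and is the identity on the other sides.

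A function in $\Fun$ evaluates to a Laurent polynomial in the $\delta_E$, with exponents in $\Z^n/\Z(1,\dots,1)$. Let $\varepsilon$ extract the coefficient of the monomial whose exponents on $AP,PB,BQ,QC,CR,RA$ are
\[
e_2,\quad-e_1,\quad e_3,\quad-e_2,\quad e_1+e_4,\quad-e_3-e_4.
\]

For $\Theta$, these exponents determine the states on all six legs, and the permutations $\sigma_E$ match these states along the bands. So $\pm\varepsilon(\Theta)$ is the value of $\theta$ at
\[
(x_1,\xi_1,x_2,\xi_2,\omega,\eta)=(e_2,\ e_1^*,\ e_3,\ e_2^*,\ e_1\wedge e_4,\ e_3^*\wedge e_4^*).
\]
There $s_1=s_2=s_3=0$, and $K_1,K_2,K_3$ send $e_1\mapsto e_2\mapsto e_3\mapsto e_1$. The value of $\theta$ is $-1$.

Now suppose that $\varepsilon(\Tr_W)\neq0$, and choose a state of $W$ that contributes. The local system permutes the coordinate lines. On the universal cover we may therefore number these lines globally, starting from the chosen lift of $\hexa$. The lifted state defines a function $f$ from faces to $\Z^n/\Z(1,\dots,1)$, which increases by $e_I$ across an edge in state $I$. The exponent of $\delta_E$ is the increment of $f$ along $E$. So, after adding a constant, the values of $f$ at $A,P,B,Q,C,R$ are
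\[
e_1,\quad e_1+e_2,\quad e_2,\quad e_2+e_3,\quad e_3,\quad e_1+e_3+e_4.
\]
This gives the required ranks.

For $y\in\Z^n$, let $\|y\|$ be the sum of its two largest entries minus $2|y|/n$. This function is subadditive, is unchanged by adding $(1,\dots,1)$, and satisfies $\|e_I\|=w_2(|I|)$. Hence
\[
d_2(R,P)\geq\|e_2-e_3-e_4\|=1+2/n,\qquad d_2(R,Q)\geq\|e_2-e_1-e_4\|=1+2/n.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:two}}
Suppose that a basis is adapted to $\lambda_1$, $\lambda_2$ and $\lambda_3$, and expand $\Theta$ in it. By Lemmas~\ref{lem:cancel} and \ref{lem:theta}, every web $W$ that occurs satisfies $\Phi_{v_i}(W)\leq\kappa_i$ for $i=1,2,3$. By Lemmas~\ref{lem:planar} and \ref{lem:eps}, every such web has $\varepsilon(\Tr_W)=0$. This contradicts $\varepsilon(\Theta)\neq0$. \qed

\begin{remark}
Unless $\surf$ is the four-punctured sphere, the $\lambda_i$ can be chosen without self-folded triangles, as is assumed in \cite{DS1,DS2}. Flipping the loop of a self-folded triangle removes that triangle and creates no other. So it is enough that no prescribed arc cuts off a once-punctured monogon.

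Each of $BR,PQ,QR,RP$ meets some band loop exactly once, so it is non-separating. Consider $AC$. If $p=1$, there are no once-punctured monogons. If $p=2$ or $3$, then $\partial_R$ and $\partial_P$ bound the same component of $\surf\setminus\Sigma$, while $\partial_O$ does not, so $AC$ is non-separating. If $p\geq4$, one side of $AC$ contains two punctures, and the other is a once-punctured disk only for the four-punctured sphere.
\end{remark}

The correction term in \eqref{eq:theta1} vanishes when $n=4$, so in that rank $\Theta$ is itself the trace of a web and the obstruction disappears. In view of the basis of \cite{GPPSS} in the disk, we ask the following.

\begin{question}
For $n=4$, is there a basis of embedded webs on $\surf$ that is adapted to every ideal triangulation?
\end{question}

\end{document}
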